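\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amscd}

\title[Localization and good reduction of saturated categories]{Bousfield localization and good reduction\\ of saturated categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F08 (primary); 14A22, 18G80 (secondary)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem*{ex}{Example}
\newtheorem{para}[thm]{}

\newcommand{\CG}{\mathcal{G}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
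\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\id}{id}

\begin{document}

\begin{abstract}
By the theorem of Thomason and Trobaugh, a perfect complex on an open subset
$U\subset\spec R$ extends to $R$ once it is tensored with a complex of class
zero. We prove a counterpart for smooth and proper dg categories. There are an
integer $N$ and a phantom category $\CW$ over $\ZZ[1/N]$, nonzero at every
point, with the following property. If $R$ is an excellent regular
$\ZZ[1/N]$-algebra of finite dimension and $X$ is any smooth projective scheme
over $U$, then $\Perf(X)\otimes\CW$ is the localization of a smooth and proper
category over $R$. In particular, after tensoring with $\CW$, all smooth
projective varieties over $\QQ$ have good reduction outside one and the same
finite set of primes. We also show that a smooth and proper category has good
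reduction up to a phantom component if, and only if, its motive together with
its Euler form has good reduction.
\end{abstract}

\maketitle

\section*{Introduction}

Two questions accompany any theory of localization: which localizations exist,
and which finite objects of a localized category come from finite objects of the
original one. For derived categories in algebraic geometry both have been
answered. Neeman \cite{N1} classified the Bousfield localizations over a
noetherian ring. Alonso, Jerem\'{\i}as and Souto \cite[Theorems 4.12 and
5.3]{AJS} classified the rigid ones over a noetherian formal scheme, and showed
that those compatible with the tensor product consist in discarding the
complexes supported on a subset stable under specialization. The second question
is settled by the theorem of Thomason and Trobaugh \cite{TT}, \cite{N2}. The
only obstruction to extending a perfect complex from an open subset is its class
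in $K_0$. It disappears on tensoring with $\CO\oplus\CO[1]$, a complex that has
class zero and vanishes nowhere.

A localization compatible with the tensor product acts on linear categories as
well as on complexes. The finite objects are then the \emph{saturated}, that is,
smooth and proper, dg categories, and the second question becomes the problem of
good reduction: when does a saturated category over $U\subset\spec R$ extend to
a saturated category over $R$? There are obstructions, such as the monodromy of
periodic cyclic homology. The categories invisible to all additive invariants
are the \emph{phantoms} \cite{GO}, \cite{BGKS}, \cite{Kr}, so it is natural to
ask whether a phantom can play the role of $\CO\oplus\CO[1]$.

We show that it can. We construct a phantom $\CW$ over a ring $\ZZ[1/N]$,
nonzero at every point, such that $\Perf(X)\otimes\CW$ extends from $U$ to $R$
for every smooth projective $X\to U$ and every excellent regular
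$\ZZ[1/N]$-algebra $R$ of finite dimension (Theorem \ref{main}). Neither $N$ nor
$\CW$ depends on $X$ or on $R$. Nothing is assumed about how $X$ degenerates,
and no base change is made. The underlying result applies, over an arbitrary
$\ZZ[1/N]$-algebra, to every saturated category that has a proper model with a
Serre functor (Theorem \ref{ext}). If one prefers not to tensor, there is a
criterion closer to the original form of the theorem of Thomason and Trobaugh:
up to a phantom semiorthogonal component, good reduction is decided in $K_0$
(Theorem \ref{motivic}).

The closest earlier work is the absorption of singularities of Kuznetsov and
Shinder \cite{KS}. For certain degenerations, notably nodal ones satisfying a
global condition, they remove a subcategory that carries the singularities and
are left with a saturated family. We use the same principle, and prove that after
tensoring with a phantom the required subcategory can always be created. The
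other main source is Efimov's embedding of phantoms into categories with a full
exceptional collection \cite{Ef}. From it we take the idea that the vanishing of
the class of a bimodule should be exploited through Thomason's theorem on dense
subcategories. Gluing of dg categories is a standard tool \cite{KL}, and our
initial phantom is the one found by Krah \cite{Kr}. The related problem of
extending a semiorthogonal decomposition inside a given smooth family is
discussed in \cite{BOR}, and additive invariants of phantoms in families are
studied in \cite{Ma}.

The paper is organized as follows. The first section fixes conventions and gives
a criterion for the kernel of a functor between singular categories to be
saturated. In the second we show how to turn a functor into a localization by
gluing auxiliary categories to its source. The essential point is that one set
of auxiliary categories serves any number of copies of the functor at once. In
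the third section we deduce the extension theorem up to some constant extra
factors. In the fourth we apply this weak form twice, on the two charts of a
graded projective line, to produce a saturated category supported on a closed
subset. In the last section we use that category to eliminate the extra factors,
and we prove the main theorems.

Three questions are left open. We do not know whether one can take $N=1$,
whether the hypothesis of a model with a Serre functor can be dropped for
abstract saturated categories, or whether our extensions embed in derived
categories of smooth projective $R$-schemes.

\section{Basic facts and set-up}

\begin{para}\textbf{Linear categories.}
Let $R$ be a commutative ring. Up to the end of Section 4 we also allow $R$ to be
a graded polynomial or Laurent polynomial ring on a generator of even degree,
with zero differential. By a \emph{category} we mean an idempotent complete
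$R$-linear stable $\infty$-category that has a classical generator, or
equivalently the perfect modules over a dg $R$-algebra. Functors are exact and
$R$-linear, tensor products are derived, and $\Hom$ denotes the complex of
morphisms. We write $A^a$ for the product of $a$ copies of $A$. An object is an
\emph{extension of} $x_1,\dots,x_m$ if it has a filtration with these $m$
successive cones, in some order.

Functors $A\to B$ form a full stable subcategory of the category of kernels
$\Ind(A^\op\otimes B)$, see \cite{To}. A kernel is \emph{perfect} if it is
compact, that is, if it lies in the thick subcategory generated by the kernels
$y\otimes\Hom(x,-)$. The category $A$ is \emph{proper} if its Hom complexes are
perfect over $R$, \emph{smooth} if $\id_A$ is perfect, and \emph{saturated} if
it is both. Every functor with smooth source is perfect.
\end{para}

\begin{para}\textbf{Near-equivalences.}
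Call a functor $\lambda$ \emph{dualizable} if it belongs to a doubly infinite
chain of adjoint functors, and write $\lambda^*$ for its right adjoint.
Dualizable functors are closed under composition, cones and retracts. Call $A$
\emph{Gorenstein} if each object $x$, viewed as a functor $\Perf(R)\to A$, is
dualizable. Such a category is proper. A proper category with a Serre functor
$S$, for instance a saturated one, is Gorenstein, the chain being
\[\cdots\dashv\Hom(S^{-1}x,-)\dashv x\dashv\Hom(x,-)\dashv Sx\dashv\cdots.\]

Between Gorenstein categories, perfect functors are dualizable. The composite of
a perfect functor with a dualizable one, on either side, is perfect, as one sees
on the generators $y\otimes\Hom(x,-)$. Therefore Gorenstein categories form a
2-category whose categories of morphisms are the Verdier quotients of the
dualizable functors by the perfect ones. A dualizable functor is a
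\emph{near-equivalence} if it becomes an equivalence there. Adjunctions persist
in the quotient, so the unit and the counit of a near-equivalence have perfect
cones. Saturated categories become zero in the quotient.
\end{para}

\begin{lem}\label{gap}
Let $\lambda\colon A\to E$ be a near-equivalence between Gorenstein categories
whose counit $\lambda\lambda^*\to\id$ is an isomorphism. Then
$P:=\ker\lambda$ is saturated. It is a semiorthogonal component of $A$, so its
formation commutes with tensor products and with base change.
\end{lem}

\begin{proof}
Let $j\colon P\to A$ be the inclusion. The perfect functor
$\Theta:=\fib(\id\to\lambda^*\lambda)$ takes values in $P$, and $\Theta=jr$ with
$r$ right adjoint to $j$. This gives the decomposition of $A$ into $\lambda^*E$
and $P$. The left adjoint of $\lambda$ is fully faithful too, so $j$ has a left
adjoint $l$. Now $\id_P=r\Theta j$ is perfect, because
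\[r\circ(y\otimes\Hom(x,-))\circ j=ry\otimes\Hom(lx,-).\]
Finally, $P$ is proper because $A$ is.
\end{proof}

\begin{para}\textbf{Localization.}\label{loc}
Fix homogeneous elements $f_1,\dots,f_r\in R$ and let
$\kappa:=\bigotimes_i\cone(f_i)$ be their Koszul complex. Let $Z$ be their zero
locus and $U$ its complement. We allow $r=0$, in which case $\kappa=R$ and
$U=\emptyset$. For a category $A$, let $A_U$ be the idempotent completion of
the quotient of $A$ by the thick subcategory generated by $\kappa\otimes A$. It
consists of the compact objects in the Bousfield localization of $\Ind(A)$
whose acyclization functor is $\mathbf{R}\varGamma_Z$. For $r=1$ it is obtained
by inverting $f_1$. This operation commutes with tensor products, and so it
applies to kernels. We will use three known results.
\begin{enumerate}
\item[(T1)] If $g$ generates a category $A$ and $x\in A$ has class zero in
$K_0(A)$, then $x$ is an extension of finitely many shifts of $g$
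\cite[Theorem 2.1]{Th}.
\item[(T2)] An object of $A_U$ of class zero is the restriction of an object of
$A$. If $y\in\Ind(A)$ restricts to such an object, there is a map $x\to y$ with
$x\in A$ that is an isomorphism over $U$ \cite{TT}, \cite[Theorem 2.1]{N2}.
\item[(HN)] Two perfect complexes over a noetherian ring that have the same
support generate the same thick subcategory \cite{N1}.
\end{enumerate}
The \emph{support} of a proper category over an ordinary ring is the support of
$\End(\psi)$, for any generator $\psi$. It is the closed set of points where the
fibre of the category is nonzero. We say that a saturated category $\Psi$
\emph{covers} $Z$ if $\kappa$ belongs to the thick subcategory of $\Perf(R)$
generated by $\End(\psi)$.
\end{para}

\begin{para}\textbf{Phantoms.}\label{phantom}
A saturated category $\Phi$ is a \emph{phantom} if $[\id]=0$ in
$K_0(\Phi^\op\otimes\Phi)$. Equivalently, $K_0(\Phi\otimes A)=0$ for every
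category $A$. A saturated category with a semiorthogonal decomposition is a
phantom if, and only if, all its components are.

Krah \cite[Theorem 1.1]{Kr} proved that the blow-up $Y$ of the complex plane in
ten general points has an exceptional collection of thirteen line bundles that is
not full. Generality means here the vanishing of finitely many spaces of
sections, so the points can be taken rational. Spread out the surface and the
collection over
\[k:=\ZZ[1/N],\]
with $N$ even, and let $\Phi\subset\Perf(Y)$ be the orthogonal of the
collection. It is saturated over $k$. Its support is closed and contains the
generic point, so it is $\spec k$. Since $Y$ also has a full exceptional
collection of length thirteen, $K_0(Y\times_kY)$ is free on the external products
of the line bundles with their duals. Hence $K_0(\Phi^\op\otimes\Phi)=0$ and
$\Phi$ is a phantom.

We fix $N$, $k$ and $\Phi$ from now on, and \emph{all rings will be
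$k$-algebras}. A category over $k$ and its base change to $R$ are denoted by the
same letter. By (HN), a saturated category over $k$ with full support covers
every $Z$.
\end{para}

\section{Turning a functor into a localization}

In this section all categories are Gorenstein and all functors are dualizable.

\begin{para}\textbf{Gluing.}
Given $h\colon A_2\to A_1$, let $A=A_1\ltimes_hA_2$ be the category of triples
$(x_1,x_2,hx_2\to x_1)$ with $x_i\in A_i$. The projections $q_i(x)=x_i$ have
fully faithful left adjoints $\iota_1(x)=(x,0,0)$ and $\iota_2(x)=(hx,x,\id)$.
We have $q_2\iota_1=0$ and $q_1\iota_2=h$, and there is a cocartesian square
\begin{equation}\label{po}
\begin{CD}
\iota_1hq_2 @>>> \iota_2q_2\\
@VVV @VVV\\
\iota_1q_1 @>>> \id_A.
\end{CD}
\end{equation}
A \emph{gluing} of several categories is one obtained from them by repeating
this operation. It has a semiorthogonal decomposition into those categories.
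\end{para}

\begin{lem}\label{glue}
The functors $\iota_i$ and $q_i$ are dualizable and $A$ is Gorenstein. The cone
of $\iota_iq_i\to\id$ factors through the other component. If one component is
saturated, the inclusion of the other is a near-equivalence, and if both are
saturated then so is $A$. If $h$ is perfect, then
$(q_1,q_2)\colon A\to A_1\times A_2$ is a near-equivalence.
\end{lem}

\begin{proof}
Let $h'$ be left adjoint to $h$. The left adjoints of $\iota_1$ and $\iota_2$
are $\cone(hq_2\to q_1)$ and the pushout of $h'q_1\leftarrow h'hq_2\to q_2$.
Also $q_2^*=\cone(\iota_1h\to\iota_2)$, and $q_1^*$ is an extension of $\iota_1$
and $q_2^*h^*$. So the class of functors generated under composition and cones
by the $\iota_i$, the $q_i$ and the dualizable functors between the components
is closed under both adjoints. This proves the first assertion. The others are
read off from (\ref{po}) and from the values of the $q_i\iota_j$.
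\end{proof}

\begin{para}\textbf{Functors on a gluing.}
Suppose given $\lambda_i\colon A_i\to E$ and a map
$\gamma\colon h\to\lambda_1^*\lambda_2$, or equivalently a map
$\lambda_1h\to\lambda_2$. Define $\lambda\colon A\to E$ by letting $\lambda(x)$
be the pushout of $\lambda_1x_1\leftarrow\lambda_1hx_2\to\lambda_2x_2$. Then
$\lambda\iota_i=\lambda_i$ and $q_i\lambda^*=\lambda_i^*$. The counit of
$\lambda$ is an isomorphism exactly when the square
\begin{equation}\label{crit}
\begin{CD}
\lambda_1h\lambda_2^* @>>> \lambda_2\lambda_2^*\\
@VVV @VVV\\
\lambda_1\lambda_1^* @>>> \id_E
\end{CD}
\end{equation}
is cocartesian. When $h=\lambda_1^*\lambda_2$ and $\gamma=\id$ we speak of the
\emph{universal gluing} of $\lambda_1$ and $\lambda_2$.

For a functor $\mu\colon\Psi\to E$, put $\mu_1:=\mu$ and let
$\mu_m\colon\Psi_m\to E$ be the universal gluing of $\mu_{m-1}$ and $\mu$.
Denote by $i_1,\dots,i_m\colon\Psi\to\Psi_m$ the inclusions.
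\end{para}

\begin{lem}\label{lift}
With a suitable numbering of the factors, the following hold.
\begin{enumerate}
\item An extension of $\mu c_1,\dots,\mu c_m$, where $c_j\colon F\to\Psi$, is
isomorphic to $\mu_mc$ for some extension $c$ of the functors $i_jc_j$.
\item An extension of $n_1\mu^*,\dots,n_m\mu^*$, where $n_j\colon\Psi\to F$, is
isomorphic to $n\mu_m^*$ for some extension $n$ of the functors $n_ji_j^*$.
\end{enumerate}
\end{lem}

\begin{proof}
In a universal gluing, adjunction gives
\begin{align*}
\Hom(\iota_1c_1,\iota_2c_2)&=\Hom(c_1,\lambda_1^*\lambda_2c_2)
   =\Hom(\lambda_1c_1,\lambda_2c_2),\\
\Hom(n_2q_2,n_1q_1)&=\Hom(n_2,n_1\lambda_1^*\lambda_2)
   =\Hom(n_2\lambda_2^*,n_1\lambda_1^*).
\end{align*}
These identifications are induced by composing with $\lambda$ and with
$\lambda^*$, respectively. Thus the connecting map of an extension lifts, and
both claims follow by induction on $m$.
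\end{proof}

\begin{lem}\label{exact}
Let $\lambda_i\colon A_i\to E$ be functors and let $s\colon E\to A_1$ satisfy
$\lambda_1s\cong\id$. Let $I$ be the fibre of the resulting map
$s\to\lambda_1^*$, and suppose that $I\cong n\lambda_2^*$ for some
$n\colon A_2\to A_1$. Then there are a functor $h=\cone(n\to s\lambda_2)$ and a
map $\gamma\colon h\to\lambda_1^*\lambda_2$ for which the square
\textup{(\ref{crit})} is cocartesian.
\end{lem}

\begin{proof}
The unit gives a map $n\to n\lambda_2^*\lambda_2=I\lambda_2$. Define $h$ and
$\gamma$ by the map of cofibre sequences
\[(n\to s\lambda_2\to h)\longrightarrow
  (I\lambda_2\to s\lambda_2\to\lambda_1^*\lambda_2)\]
that is the identity in the middle. Composing with $\lambda_2^*$ and applying
the counit of $\lambda_2$, we obtain a map
\[(n\lambda_2^*\to s\lambda_2\lambda_2^*\to h\lambda_2^*)\longrightarrow
  (I\to s\to\lambda_1^*).\]
Its first component is an isomorphism by the triangle identity. So the square
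formed by the other two components is cocartesian. Applying $\lambda_1$ gives the
left square of
\[\begin{CD}
\lambda_2\lambda_2^* @>>> \lambda_1h\lambda_2^* @>>> \lambda_2\lambda_2^*\\
@VVV @VVV @VVV\\
\id @>>> \lambda_1\lambda_1^* @>>> \id.
\end{CD}\]
Both horizontal composites are isomorphisms, hence the outer rectangle is
cocartesian. Therefore so is the right square, which is (\ref{crit}).
\end{proof}

\begin{prop}\label{surgery}
Let $\lambda\colon A\to E$ and $\mu\colon\Psi\to E$ be functors, with $\Psi$
saturated. Suppose that $K:=\cone(\lambda\lambda^*\to\id)$ is an extension of
$m$ functors $\mu w_j\mu^*$, where $w_j\colon\Psi\to\Psi$. Then $\lambda$ extends
to a functor
\[\lambda'\colon A'=(\Psi_m\ltimes A)\ltimes\Psi_m\longrightarrow E\]
whose counit is an isomorphism. Moreover:
\begin{enumerate}
\item If $\lambda$ is a near-equivalence, then $\ker\lambda'$ is saturated.
\item If $\mu$ and the $w_j$ vanish over $U$, then
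$(\ker\lambda')_U\simeq\ker(\lambda_U)\times\Psi_U^{2m}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lift}(1) we have $K[-1]\cong\mu_mc$, where $c$ is an extension of
the functors $i_jw_j\mu^*[-1]$. Let $\lambda_1\colon A_1=\Psi_m\ltimes A\to E$
be the universal gluing of $\mu_m$ and $\lambda$. As in the proof of that lemma,
the map $\mu_mc\to\lambda\lambda^*$ lifts to a map
$\iota_1c\to\iota_2\lambda^*$. Its cone $s$ satisfies $\lambda_1s\cong\id$.

Let us compute $I=\fib(s\to\lambda_1^*)$. Applying $q_2$ to $s\to\lambda_1^*$
gives the composite $\lambda^*\to\lambda^*\lambda\lambda^*\to\lambda^*$, so
$q_2I=0$. Next, $s\to\lambda_1^*$ is the unit of $\lambda_1$ evaluated at $s$.
After applying $q_1$, this unit becomes an isomorphism on $\iota_2\lambda^*$,
since the gluing is universal, and it becomes $c\to\mu_m^*\mu_mc$ on $\iota_1c$.
Therefore
\[I\cong\iota_1\circ\cone(\id\to\mu_m^*\mu_m)\circ c.\]
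This is an extension of $m$ functors of the form $v_jw_j\mu^*$. By Lemma
\ref{lift}(2), $I\cong n\mu_m^*$ with $n$ an extension of the $v_jw_ji_j^*$.
Lemma \ref{exact}, with $\lambda_2=\mu_m$, now gives $A'$ and $\lambda'$.

The inclusion $A\to A'$ is a near-equivalence by Lemma \ref{glue}, so (1)
follows from Lemma \ref{gap}. Under the hypothesis of (2), the functors $\mu_m$
and $n$ vanish over $U$, and hence so does every gluing functor that we have
used. Thus $A'_U\simeq A_U\times\Psi_U^{2m}$, and $\lambda'_U$ is the projection
followed by $\lambda_U$.
\end{proof}

The next lemma provides the hypothesis of the proposition, with a number $m$
that does not grow when the functor is replaced by many copies of itself.

\begin{lem}\label{uniform}
Let $E=E_0\otimes\Phi$, let $K$ be a perfect endofunctor of $E$ that vanishes
over $U$, and let $\Psi$ be a saturated category covering $Z$. Put
$w:=\kappa\otimes-\colon\Psi\to\Psi$. There is an integer $m$ with the following
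property. For every $a\geq1$ there is a functor $\mu\colon\Psi\to E^a$,
vanishing over $U$, such that the endofunctor $K\times\dots\times K$ of $E^a$ is
an extension of $m$ shifts of $\mu w\mu^*$.
\end{lem}

\begin{proof}
Let $e$ and $\psi$ be generators of $E$ and $\Psi$. Put
\[V:=\kappa\otimes\kappa\otimes\kappa^\vee\otimes\End(\psi)^\vee,\qquad
  g:=e\otimes V\otimes\Hom(e,-).\]
As $\Psi$ covers $Z$, the complexes $V$ and $\kappa$ generate the same thick
subcategory. So $g$ generates the category of perfect endofunctors of $E$ that
vanish over $U$. That category has $\Phi$ as a tensor factor, so its $K_0$ is
zero. By (T1), $K$ is an extension of some number $m_0$ of shifts of
$g\oplus g[1]$.

Given $a$, let $\mu:=(e,\dots,e)\otimes\kappa\otimes\Hom(\psi,-)$. Endofunctors
of $E^a$ are $a\times a$ matrices, and $\mu w\mu^*$ is the matrix with all
entries equal to $g$. Consider its endomorphism that is zero on the diagonal
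entries and the identity on the others. The cone is the diagonal matrix with
entries $g\oplus g[1]$. Thus $m=2m_0$ works for every $a$.
\end{proof}

\section{Extension up to constant factors}

We first construct the phantom that appears in the main theorems.

\begin{prop}\label{G}
There are an integer $n$, a gluing $D$ of $n$ copies of $\Phi$ over $k$, and a
functor $\lambda_0\colon D\to\Phi^n$ whose counit is an isomorphism, such that
$\CG:=\ker\lambda_0$ is a phantom with support $\spec k$.
\end{prop}

\begin{proof}
Apply Lemma \ref{uniform} with $R=k$, $r=0$, $E=\Psi=\Phi$ and $K=\id$. Let
$n:=2m$ and take $a=n+1$. Proposition \ref{surgery}, with $A=0$, gives a gluing
$D$ of $n$ copies of $\Phi$ and a functor $D\to\Phi^{n+1}$ with fully faithful
right adjoint. Let $\lambda_0$ be its composite with the projection to the first
$n$ factors. Its kernel $\CG$ is a saturated semiorthogonal component of the
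phantom $D$, so it is a phantom. It contains a copy of the last factor $\Phi$,
so it has full support.
\end{proof}

We fix $n$, $D$, $\lambda_0$ and $\CG$. What matters is that the source and the
target of $\lambda_0$ are made of the same number of copies of $\Phi$. After
tensoring with a singular category, their singularities can then be matched.

\begin{prop}\label{weak}
Let $B$ be a Gorenstein category over $R$ such that $B_U$ is smooth, and let
$\Psi$ be a saturated category covering $Z$. For every sufficiently large $m$
the following holds: for all $a\geq1$ there is a saturated category $P$ over $R$
with
\[P_U\simeq(B_U\otimes\CG)^a\times\Psi_U^m.\]
\end{prop}

\begin{proof}
The category $B_U\otimes D$ is a gluing of $n$ copies of $B_U\otimes\Phi$. Each
of its gluing functors has smooth source, so it is perfect. It has class zero,
because the category of perfect kernels to which it belongs has a phantom as a
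tensor factor. Using (T2), extend these functors one after another to perfect
functors over $R$. We obtain a gluing $A$ of $n$ copies of $B\otimes\Phi$, along
perfect functors, with $A_U\simeq B_U\otimes D$.

Put $E:=(B\otimes\Phi)^n$. By Lemma \ref{glue}, the product of the projections
$q\colon A\to E$ is a near-equivalence. Over $U$, both $q_U$ and
$\id\otimes\lambda_0$ are perfect of class zero. By (T2) there is a perfect
functor $p\colon A\to E$ with $p_U\cong\id\otimes\lambda_0$, and there is a
perfect functor $q'$ with a map $q'\to q$ that is an isomorphism over $U$. Set
\[\lambda:=p\oplus\cone(q'\to q).\]
Modulo perfect functors $\lambda$ is isomorphic to $q$, so it is a
near-equivalence. Over $U$ it is $\id\otimes\lambda_0$. It follows that
$K:=\cone(\lambda\lambda^*\to\id)$ is perfect and vanishes over $U$, and that
$\ker(\lambda_U)\simeq B_U\otimes\CG$.

Let $m_1$ be the integer that Lemma \ref{uniform} attaches to $K$. For any $a$,
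Proposition \ref{surgery} applies to
$\lambda\times\dots\times\lambda\colon A^a\to E^a$ and yields a saturated
category whose localization is $(B_U\otimes\CG)^a\times\Psi_U^{2m_1}$. For
$m\geq2m_1$ we multiply it by $\Psi^{m-2m_1}$.
\end{proof}

\section{Saturated categories with closed support}

The factors $\Psi_U$ in Proposition \ref{weak} disappear if $\Psi$ is supported
on $Z$. In this section we construct such a $\Psi$. We will glue two smooth
categories over $k[t]$, both supported at $t=0$, in such a way that the result
is proper. The first of them is modelled on Broughton's polynomial $ty+y^2z$
\cite{Br}, which has critical points only when $t=0$.

\begin{para}\textbf{Two charts.}\label{charts}
Consider the graded rings
\[S_+:=k[b],\qquad S_-:=k[z],\qquad S:=k[b,b^{-1}],\]
where $b$ has cohomological degree $2$ and $z=b^{-1}$. A subscript $S$ will
denote base change to $S$. Let $t$ have degree $0$. Define dg algebras over
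$S_-[t]$ and $S_+[t]$ by
\begin{align*}
Q_-&:=S_-[t]\langle\theta\rangle/(\theta^2-z), & d\theta&=t,\\
Q_+&:=S_+[t]\langle\xi,\xi'\rangle/(\xi^2,\ \xi'^2,\ \xi\xi'+\xi'\xi-1),
 & d\xi&=t,\quad d\xi'=tb/4.
\end{align*}
Here $\theta$ and $\xi$ have degree $-1$, and $\xi'$ has degree $1$. They are
finite semifree modules over $S_-[t]$ and $S_+[t]$, respectively. We also need the graded
algebras, with zero differential,
\[C_+:=S_+\langle\eta\rangle/(\eta^2-b),\qquad
  C_-:=S_-\langle\zeta\rangle/(\zeta^2+z),\]
with $\eta$ of degree $1$ and $\zeta$ of degree $-1$.

In $(C_-)_S\otimes_S(Q_-)_S$ the elements $\zeta$ and $\theta$ anticommute. The
formulas $\xi=\theta+\zeta$ and $\xi'=b(\theta-\zeta)/4$ define an isomorphism
of dg $S[t]$-algebras
\begin{equation}\label{overlap}
(Q_+)_S\cong(C_-)_S\otimes_S(Q_-)_S.
\end{equation}
Note that $Q_+/t$ is a graded $2\times2$ matrix algebra over $S_+$. Putting
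$t=0$ and $\theta=\eta^{-1}$ in (\ref{overlap}), we see that
$(C_-)_S\otimes_S(C_+)_S$ is a matrix algebra over $S$. The two factors are
opposite to each other, so each is Azumaya, and in particular smooth, over $S$.
\end{para}

\begin{lem}\label{Qsmooth}
The dg algebras $Q_-$ and $Q_+$ are smooth over $k[t]$.
\end{lem}

\begin{proof}
The algebra $Q_-$ is semifree over $k[t]$ on the single generator $\theta$.

Let $\partial$ be the $k[t]$-linear derivation $\partial/\partial b$ of the
graded algebra $Q_+$, which kills $\xi$ and $\xi'$. Checking on generators, we
find
\[\partial d-d\partial=(t/4)\,[\xi,-].\]
In the Hochschild cochain complex of $Q_+$ over $k[t]$, the coboundary of
$\partial$ is therefore $\pm(t/4)[\xi,-]$. The coboundary of $\xi$ is
$\pm t\pm[\xi,-]$. So for a suitable sign the coboundary of
$\partial\pm(t/4)\xi$ is $\pm t^2/4$. Thus $t^2$ acts as zero on the diagonal
bimodule in the derived category, and that bimodule is a direct summand of a
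shift of $Q_+/t^2$. Now $Q_+/t$ is smooth over $k$, being a matrix algebra over
$k[b]$. Hence it is a perfect $Q_+$-bimodule, and so is $Q_+/t^2$.
\end{proof}

\begin{lem}\label{match}
There are saturated categories $P_+$ over $S_+$ and $P_-$ over $S_-$ such that
$(P_-)_S\simeq(P_+)_S\otimes_S(C_-)_S$ and $(P_+)_S$ has $\CG_S$ as a direct
factor.
\end{lem}

\begin{proof}
The $S_\pm$-dual of $C_\pm$ is a free $C_\pm$-module of rank one on each side.
So $\Perf(C_\pm)$ is proper over $S_\pm$ and has a Serre functor. It is smooth
after inverting $b$, respectively $z$. Apply Proposition \ref{weak} on both
charts with $\Psi=\CG$. Choose one $m$ that is large enough for both, and then
take $a=m$. We obtain
\[(P_\pm)_S\simeq\bigl((C_\pm)_S\otimes\CG\bigr)^m\times\CG_S^m.\]
Tensoring $(P_+)_S$ with $(C_-)_S$ gives $(P_-)_S$ with the two groups of factors
interchanged, because $(C_-)_S\otimes_S(C_+)_S$ is a matrix algebra.
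\end{proof}

\begin{prop}\label{Omega}
There is a saturated category $\Omega$ over $k[t]$ whose support is the closed
subset $\{t=0\}$.
\end{prop}

\begin{proof}
Put $\Omega_\pm:=P_\pm\otimes_{S_\pm}Q_\pm$. This category is proper over
$S_\pm[t]$. It is also smooth over $k[t]$. Indeed, since $P_\pm$ is smooth over
$S_\pm$, the diagonal bimodule of $\Omega_\pm$ lies in the thick subcategory
generated by the bimodule induced from the diagonal of $Q_\pm$. That one is
perfect by Lemma \ref{Qsmooth}.

By Lemma \ref{match} and (\ref{overlap}), the categories $(\Omega_-)_S$ and
$(\Omega_+)_S$ are equivalent over $S[t]$. Call this category $\Omega_0$, and
define
\[\Omega:=\Omega_-\times_{\Omega_0}\Omega_+.\]

\emph{Generators.} We argue as in \cite{BV}. The objects of $\Omega$ are compact
in the fibre product of $\Ind(\Omega_-)$ and $\Ind(\Omega_+)$ over
$\Ind(\Omega_0)$. Let $x_\pm$ be a generator of $\Omega_\pm$. By (T2),
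$x_+\oplus x_+[1]$ extends to an object $y$ of $\Omega$. Let
$y':=(x_-\otimes\cone(z),0)$. Suppose that $M=(M_-,M_+)$ is right orthogonal to
$y'$ and $y$. The first condition says that $z$ is invertible on $M_-$. Then
$\Hom(y,M)=\Hom(x_+\oplus x_+[1],M_+)$, so $M_+=0$, and hence $M=0$. Thus
$y\oplus y'$ generates $\Omega$, and $\Ind(\Omega)$ is the fibre product.

\emph{Properness.} The same argument shows that
$\Perf(S_-[t])\times_{\Perf(S[t])}\Perf(S_+[t])$ is generated by
$(S_-[t],S_+[t])$ and $(\cone(z),0)$. The functor
\[\Gamma(M_-,M_+):=M_-\times_{(M_+)_S}M_+\]
sends both generators to $k[t]$, so it takes values in $\Perf(k[t])$. Each Hom
complex of $\Omega$ is obtained by applying $\Gamma$ to the pair of Hom complexes
in $\Omega_-$ and $\Omega_+$. So $\Omega$ is proper.

\emph{Smoothness.} The category $\Ind(\Omega^\op\otimes\Omega)$ is glued from the
four localizations $\Ind(\Omega_\pm^\op\otimes\Omega_\pm)$, where tensor products
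are over $k[t]$. A kernel is compact if its four restrictions are. On the charts
$(+,+)$ and $(-,-)$ the identity restricts to the identity, which is perfect.

On the chart $(-,+)$ it restricts to the diagonal bimodule $\Delta$ of
$\Omega_0$. Let $g$ generate $\Omega_-^\op\otimes\Omega_+$, let $g_0$ be its
image in $\Omega_0^\op\otimes\Omega_0$, and put $\delta:=z\otimes b-1$. The
bimodule $\Delta$ is perfect over $\Omega_0^\op\otimes\Omega_0$ and is killed by
$\delta$. So it lies in the thick subcategory generated by
$g_0\otimes\cone(\delta)$. But $z\otimes1$ and $1\otimes b$ are already
invertible on $g\otimes\cone(\delta)$. Hence, over
$\Omega_-^\op\otimes\Omega_+$, the object $g_0\otimes\cone(\delta)$ is isomorphic
to the compact object $g\otimes\cone(\delta)$. Therefore $\Delta$ is compact.
The chart $(+,-)$ is symmetric.

\emph{Support.} The element $t$ is a boundary in $Q_-$ and in $Q_+$, so the
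support is contained in $\{t=0\}$. The fibre of $\Omega$ at the generic point of
$\{t=0\}$ has $P_+\otimes\QQ$ as a localization. This is nonzero by Lemma
\ref{match}. As the support is closed, it is all of $\{t=0\}$.
\end{proof}

\begin{rem}
Belmans, Okawa and Ricolfi \cite{BOR} conjecture that, in a smooth and proper
family of varieties, nontriviality of a semiorthogonal decomposition is an open
and closed condition. The category $\Omega\times\Perf(k[t])$ shows that the
corresponding statement does not hold for saturated categories in general.
\end{rem}

\section{Good reduction}

In this section $R$ is an ordinary commutative $\ZZ[1/N]$-algebra.

\begin{thm}\label{ext}
Let $U\subset\spec R$ be a quasi-compact open subset. Let $B$ be a proper
category over $R$ with a Serre functor, such that $B_U$ is smooth. Then there is
a saturated category $P$ over $R$ with $P_U\simeq B_U\otimes\CG$.
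\end{thm}

\begin{proof}
Write the complement $Z$ of $U$ as the zero locus of $f_1,\dots,f_r$. Let
$\Omega(f_i)$ be the base change of $\Omega$ along $t\mapsto f_i$, and put
$\Psi:=\Omega(f_1)\otimes\dots\otimes\Omega(f_r)$. By Proposition \ref{Omega}
and (HN), the endomorphism complex of a generator of $\Omega$ generates the same
thick subcategory as $\cone(t)$. So the endomorphism complex of a generator of
$\Psi$ generates the same thick subcategory as $\kappa$. Thus $\Psi$ covers $Z$
and $\Psi_U=0$. Apply Proposition \ref{weak} with $a=1$.
\end{proof}

To apply this to varieties we need Gorenstein models. The next lemma supplies
them without resolution of singularities, by means of D'Anna's duplication of a
ring along a canonical ideal \cite{DA}.

\begin{lem}\label{model}
Let $R$ be excellent, regular and of finite dimension, let $U\subset\spec R$ be
open, and let $X$ be smooth and projective over $U$. There is a Gorenstein
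scheme $Y$, projective over $R$, with $Y_U\cong X\sqcup X$.
\end{lem}

\begin{proof}
We may assume that $X$ is connected. Let $\overline X$ be its closure in a
projective space over $R$. Write the canonical sheaf of $X$ as
$\CO_X(D_1-D_2)$, with $D_1$ and $D_2$ effective. Blow up the closures of the
$D_i$ and the complement of $X$. This does not change $X$. It lets us assume that
the complement of $X$ is the support of an effective Cartier divisor $H$, and that the canonical
sheaf of $X$ extends to a line bundle $L$.

An excellent scheme has a projective birational Cohen--Macaulay model that is an
isomorphism over its Cohen--Macaulay locus \cite{Ce}. So we may also assume that
$\overline X$ is Cohen--Macaulay. Its canonical sheaf $\omega$ is torsion free,
and $\omega\otimes L^{-1}$ is trivial on $X$. For large $l$ the trivialization
extends to an embedding $\omega\otimes L^{-1}(-lH)\to\CO_{\overline X}$. Its
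image $\CI$ is an ideal that is locally a canonical module and is the unit ideal
on $X$.

Let $Y$ be the finite $\overline X$-scheme with
\[\CO_Y=\CO_{\overline X}\times_{\CO_{\overline X}/\CI}\CO_{\overline X}
       =\{(u,u+v)\mid u\in\CO_{\overline X},\ v\in\CI\}.\]
Then $Y_U\cong X\sqcup X$. As a module, $\CO_Y\cong\CO_{\overline X}\oplus\CI$
is maximal Cohen--Macaulay. So $Y$ is Cohen--Macaulay, and its canonical module
is locally $\mathcal{H}om(\CO_Y,\CI)\cong\CI\oplus\CO_{\overline X}$. Let $\tau$ be the
projection $(u,u+v)\mapsto v$. The multiple $(u,u+v)\tau$ has components
$(v,u+v)$. Hence $\tau$ is a basis over $\CO_Y$, and $Y$ is Gorenstein.
\end{proof}

\begin{thm}\label{main}
There are an integer $N$ and a phantom $\CW$ over $\ZZ[1/N]$, with support
$\spec\ZZ[1/N]$, having the following property. Let $R$ be an excellent regular
$\ZZ[1/N]$-algebra of finite dimension, let $U\subset\spec R$ be open, and let
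$X$ be smooth and projective over $U$. Then there is a saturated category $P$
over $R$ with
\[P_U\simeq\Perf(X)\otimes\CW.\]
\end{thm}

\begin{proof}
Put $\CW:=\CG\times\CG$. Let $\pi\colon Y\to\spec R$ be as in Lemma \ref{model}
and let $B:=\Perf(Y)$. It is proper over $R$, because $\pi$ is projective and
$R$ is regular. The complex $\pi^!R$ is dualizing on the Gorenstein scheme $Y$,
so it is invertible. By Grothendieck duality, tensoring with it is a Serre
functor of $B$. Finally, $B_U\simeq\Perf(X)\times\Perf(X)$ is smooth. Theorem
\ref{ext} gives the result.
\end{proof}

\begin{cor}\label{Q}
Let $R$ be a domain as in Theorem \ref{main}, with fraction field $F$. For every
smooth projective variety $X$ over $F$, the category $\Perf(X)\otimes\CW$ is the
generic fibre of a saturated category over $R$. In particular, for every smooth
projective variety $X$ over $\QQ$ it is the generic fibre of a saturated category
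over $\ZZ[1/N]$.
\end{cor}

\begin{proof}
Spread $X$ out over a nonempty open subset and apply the theorem.
\end{proof}

\begin{ex}
No finiteness theorem of Hermite--Minkowski or Shafarevich type holds for
saturated categories. Let $L$ run through the quadratic number fields. The
categories $\Perf(L)\otimes\CW_\QQ$ all become equivalent over $\overline\QQ$,
and by Corollary \ref{Q} they all have good reduction outside $N$. Yet they fall
into infinitely many equivalence classes over $\QQ$. Indeed, the zeroth
Hochschild cohomology of such a category is
$L\otimes_\QQ\mathrm{HH}^0(\CW_\QQ)$. This is a nonzero finite-dimensional
commutative algebra, and its residue fields are number fields containing $L$. So
it determines $L$ up to finitely many choices.
\end{ex}

We end with the criterion that does not involve tensoring. Condition (2) below
says that the noncommutative motive of $T$, together with its Euler form, is the
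localization of that of a saturated category over $R$.

\begin{thm}\label{motivic}
Let $U=\spec R[1/f]$ and let $T$ be a saturated category over $R[1/f]$. The
following are equivalent.
\begin{enumerate}
\item There is a saturated category $A$ over $R$ such that $A_U$ has a
semiorthogonal decomposition into $T$ and a phantom.
\item There are a saturated category $A$ over $R$ and a functor
$\lambda\colon A_U\to T$ such that $[\lambda\lambda^*]=[\id]$ in
$K_0(T^\op\otimes T)$ and $[\lambda^*\lambda]=[\id]$ in
$K_0(A_U^\op\otimes A_U)$.
\end{enumerate}
\end{thm}

\begin{proof}
A functor between saturated categories that factors through a phantom has class
zero. So if (1) holds, the left adjoint of the inclusion of $T$ satisfies (2).

Assume (2), and work over $R[1/f]$. Let $e$ and $\varphi$ be generators of $T$
and $\Phi$, and put $\mu:=e\otimes\Hom(\varphi,-)\colon\Phi\to T$. Since $\Phi$
has full support over $k$, the functor $\mu\mu^*$ generates $T^\op\otimes T$. The
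cone of the counit of $\lambda$ has class zero. By (T1) it is an extension of
shifts of $\mu\mu^*$. Proposition \ref{surgery} gives a functor
\[\lambda'\colon(\Phi_m\ltimes A_U)\ltimes\Phi_m\longrightarrow T\]
whose source has a semiorthogonal decomposition into $T$ and $\ker\lambda'$.

By Lemma \ref{glue}, the fibre $\Theta$ of the unit of $\lambda'$ differs from
the functor induced by the fibre of the unit of $\lambda$ by functors that factor
through the phantom $\Phi_m$. So $[\Theta]=0$. In the notation of Lemma
\ref{gap}, the identity $r\Theta j$ of $\ker\lambda'$ then has class zero, and
$\ker\lambda'$ is a phantom.

Each gluing functor in the source of $\lambda'$ has a phantom as its source or
target, so it has class zero. By (T2) these functors extend to $R$, one after
another. The resulting gluing of $A$ with $2m$ copies of $\Phi$ is saturated over
$R$ and satisfies (1).
\end{proof}

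\end{document}
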